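\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ranexp}{\R_{\mathrm{an},\exp}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}

\title{Logarithmic bounds in the Yomdin--Gromov lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a subset of the unit cube of dimension $\mu$, format $F$ and degree $D$ in an analytically generated sharply o-minimal structure is covered by $\poly_F(D)\cdot(\log r)^\mu$ definable $C^r$-charts. The previous bound, even for semialgebraic sets, was $\poly_F(D)\cdot r^\mu$. We prove that the new dependence on $r$ is optimal.

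For the expansion of such a structure by the exponential function, we construct polynomially many $C^\infty$ charts whose Taylor coefficients of order $k$ are at most $\poly_F(D,\log k)^k$. The same holds uniformly in families, without complexity bounds, in $\Ranexp$. In particular, bounded sets definable in $\R_{\exp}$ have mild parameterizations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

This paper improves the sharp Yomdin--Gromov lemma of Carmon~\cite{C}. Let $I=(0,1)$. For a map $\phi$ and a multi-index $\alpha$, write $[\phi]_\alpha=\|\partial^\alpha\phi\|/\alpha!$, with the maximum norm on the target. A \emph{$C^r$-chart} is a $C^r$ map on $I^\mu$ with $[\phi]_\alpha\le1$ for all $|\alpha|\le r$. Yomdin and Gromov~\cite{Y,G} showed that a semialgebraic subset of the unit cube is a union of images of $C^r$-charts, whose number depends only on $r$ and the complexity of the set. Binyamini--Novikov~\cite[Theorem 1]{BN} bounded this number by $r^\mu$ times a polynomial in the degree, where $\mu$ is the dimension. Carmon~\cite[Theorem B]{C} obtained the same bound in all analytically generated structures.

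Throughout, $\{\cS_{F,D}\}$ is an analytically generated sharply o-minimal structure with sharp cell decomposition, in the sense of~\cite{C}. Our first result replaces $r$ by $\log r$ in Carmon's bound, and leaves the rest of the statement unchanged.

\begin{maintheorem}\label{A}
Let $X\subset[0,1]^n$ be a set of dimension $\mu$ in $\cS_{F,D}$, and let $r\ge2$. Then $X$ is the union of the images of
\[
\poly_F(D)\cdot(\log r)^\mu
\]
$C^r$-charts $I^\mu\to X$, each of format $O_F(1)$ and degree $\poly_F(D,r)$.
\end{maintheorem}

This has the correct order in $r$, already for sets defined by quadrics.

\begin{maintheorem}\label{B}
Let $\mu\ge1$, $r\ge3$ and $X=\{(\xi,\eta)\in[0,1]^2:\xi\eta=2^{2-r}\}^\mu$. Every cover of $X$ by images of $C^r$-charts $I^\mu\to X$, definable or not, has at least $(\log(r-1)/(8\mu))^\mu$ members.
\end{maintheorem}

Suppose now that $\cS$ contains $\exp|_{[0,1]}$. Binyamini--Carmon--Novikov~\cite{BCN2} have shown that its expansion $\cS(\exp)$ by the unrestricted exponential is sharply o-minimal and satisfies Wilkie's conjecture. Their proof avoids smooth parameterizations, and \cite[Remark 4.3]{C} records the lack of a sharp Yomdin--Gromov lemma in this setting. We prove one in which the same charts serve for all orders.

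\begin{maintheorem}\label{Cthm}
Let $X\subset[0,1]^n$ be a set of dimension $\mu$, format $F$ and degree $D$ in $\cS(\exp)$. Then $X$ is the union of the images of $\poly_F(D)$ smooth maps $\phi:I^\mu\to X$, each of format $O_F(1)$ and degree $\poly_F(D)$ in $\cS(\exp)$, such that
\begin{equation}\label{logmild}
[\phi]_\alpha\le\big(K\log^A(e+|\alpha|)\big)^{|\alpha|}\qquad\text{for all }\alpha,
\end{equation}
where $K=\poly_F(D)$ and $A=O_F(1)$.
\end{maintheorem}

\begin{maintheorem}\label{D}
Let $\{X_\lambda\}$ be a family of subsets of $[0,1]^n$ of dimension at most $\mu$, definable in $\Ranexp$. There are constants $N,K,A$ such that each $X_\lambda$ is the union of the images of at most $N$ smooth maps $I^\mu\to X_\lambda$ satisfying \eqref{logmild}. These maps form finitely many definable families.
\end{maintheorem}

Subdividing the cube turns Theorems~\ref{Cthm} and~\ref{D} into covers by $\poly_F(D)(\log r)^{A\mu}$ and $O((\log r)^{A\mu})$ $C^r$-charts, respectively. By Theorem~\ref{B}, one cannot take $A<1$. We do not determine the optimal power of $\log r$ in these two structures.

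A bound polynomial in $r$ was first proved by Cluckers--Pila--Wilkie~\cite{CPW} for power-subanalytic families, and Van Hille~\cite{V2} improved it to $O(r^\mu)$. For structures with sharp derivatives, Binyamini--Novikov--Zak~\cite{BNZ2} cover a set up to distance $\eps$ by $\poly_F(D,r,|\log\eps|)$ charts.

A map is \emph{$C$-mild} if $[\phi]_\alpha\le(B|\alpha|^C)^{|\alpha|}$ for some $B$ and all $\alpha$. Uniform $C$-mild parameterizations were known with $C=2$ for subanalytic families~\cite{BN}, with any $C>1$ for power-subanalytic families~\cite{V2}, and with any $C>0$ for power-subanalytic curves~\cite{V1}. Maps satisfying \eqref{logmild} are $C$-mild for every $C>0$. Pila~\cite{P} proposed to deduce Wilkie's conjecture from conjectural mild parameterizations of the sets $Y\cap V$, where $Y\subset I^n$ is definable in $\R_{\exp}$ and $V$ is algebraic, with $B$ and the number of maps polynomial in the degree of $V$. Theorem~\ref{Cthm} supplies such parameterizations, on taking for $\cS$ the structure $\R^{\mathrm{RE}}$ generated by the restricted exponential and sine. Our maps are definable in $\R^{\mathrm{RE}}(\exp)$; we do not claim that they are definable in $\R_{\exp}$.

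\subsection{Difference from earlier constructions}
The factor $r^\mu$ in \cite{BN,V2} comes from a substitution of the form $x=s^r$, followed by a subdivision of each coordinate into about $r$ equal parts. We keep the substitution. However, a function holomorphic on a whole annulus stays bounded on much larger discs in the variable $s$, and so a geometric subdivision suffices. To use this in several variables, we first reduce to products of annuli.

With the unrestricted exponential, we use preparation theorems only to estimate derivatives in one variable. An interpolation argument makes these estimates uniform in the variables already parameterized. This replaces the usual induction on the order of differentiation, so the complexity of high derivatives plays no role.

\subsection{Conventions}
We refer to \cite{BNZ1,BCN1} for sharp o-minimality and complex cells. The input of each statement has format $F$ and degree $D$. A set or function is \emph{controlled} if it has format $O_F(1)$ and degree $\poly_F(D)$, and \emph{few} means $\poly_F(D)$ many. The letters $K,A\ge1$ denote quantities bounded by $\poly_F(D)$ and $O_F(1)$ respectively, which may increase from line to line.

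A union of few controlled sets is controlled. So is a set defined by a formula of length $O_F(1)$ in controlled sets, whatever real constants it involves. Sharp cell decomposition gives controlled choice functions \cite[Section 2]{BNZ2}. All recursive constructions of controlled objects below have $O_F(1)$ steps.

\section{Products of hyperbolas}

For $0\le\eps\le1$ put $\Gamma_\eps=\{(\xi,\eta)\in(0,1]\times[0,1]:\xi\eta=\eps\}$. A real power series $v=\sum c_\nu T^\nu$ in several variables is \emph{$K$-bounded} if $\sum|c_\nu|(1+1/K)^{|\nu|}\le K$. This section proves the following, which is in the spirit of the rectilinear preparation of Cluckers--Miller~\cite{CM}.

\begin{proposition}\label{hyp}
Let $X\subset[0,1]^n$ be a set of dimension $\mu$ in $\cS_{F,D}$. Then $X$ is a union of few sets $v(\Gamma_{\eps_1}\times\dots\times\Gamma_{\eps_m})$, where $m\le\mu$, the components of $v$ are $K$-bounded, and the restriction of $v$ to the product is controlled.
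\end{proposition}

Recall that in a complex cell $\cC$ each coordinate $z_k$ ranges over a fiber centered at the origin: a point, disc, punctured disc, disc complement or annulus. The radii are moduli of nowhere vanishing holomorphic functions of $z_1,\dots,z_{k-1}$. The extension $\cC^\delta$ multiplies inner radii by $\delta$ and outer radii by $1/\delta$. In the extension $\cC^{\{\sigma\}}$, the parameter $\delta$ has order $\sigma$ in disc fibers, and $|\log\delta|$ has order $1/\sigma$ in the others. We write $\R_+\cC$ for the positive real part.

\begin{theorem}[Carmon]\label{carmon}
Let $X\subset\R^n$ be in $\cS_{F,D}$ and let $0<\sigma<1/\poly_F(D)$. There are $\poly_F(D,1/\sigma)$ real cellular maps $\phi:\cC^{\{\sigma\}}\to\CC^n$, controlled independently of $\sigma$, of the form
\[
\phi_k=\pm z_k^{q_k}+\theta_k(z_1,\dots,z_{k-1}),\qquad q_k\in\Z\smallsetminus\{0\},
\]
with the following properties.
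\begin{enumerate}
\item[(i)] The sets $\phi(\R_+\cC)$ cover $\R^n$. Each set $\phi(\R_+\cC^{\{\sigma\}})$ is contained in $X$ or disjoint from it.
\item[(ii)] Each $\phi_k$ vanishes identically or nowhere.
\item[(iii)] For each $k$, either $\theta_k=0$ on $\R_+\cC$, or $|\phi_k-\theta_k|\le|\phi_k|/3$ on $\R_+\cC$.
\end{enumerate}
Moreover, a controlled nowhere vanishing holomorphic function on a cell $\cC^{\{\rho\}}$ equals $z^\alpha U$, where $\log U$ is single-valued and $\log U(\cC)$ has diameter at most $K\rho$. Here $\alpha$ is an integer vector, $|\alpha|\le K$, and $\alpha_k=0$ for point and disc fibers.
\end{theorem}

Part (i) is \cite[Theorem 3.1]{C}. Parts (ii) and (iii) are obtained for the same maps in the proof of \cite[Theorem 5.3]{C}. The last assertion is \cite[Lemma 5.1]{C}. Counting the solutions of $\phi_k=\mathrm{const}$ in a non-point fiber shows that $|q_k|\le K$ there.

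Fix $\delta=e^{-3}$. For small $\sigma$, the cell $\cC^\delta$ has an $\{O(\sigma)\}$-extension inside $\cC^{\{\sigma\}}$. We can therefore choose $1/\sigma=\poly_F(D)$ so that every radius function and every nonzero $\phi_k$ has the form
\begin{equation}\label{mono}
cz^\alpha U(z),\qquad c\in\R,\quad|\alpha|\le K,\quad|\log U|\le1/10\ \text{ on }\cC^\delta.
\end{equation}
We then split every disc fiber into a point and a punctured disc. We call the resulting few maps the \emph{normal maps} of $X$. When writing $\log z$ or $z=\exp u$, we omit the coordinates with point fibers, and we let $m$ be the number of remaining coordinates.

A \emph{box} in $\R^m$ is a set
\[
\{u_0+w_1\mathbf e_1+\dots+w_m\mathbf e_m:w_k\in\R,\ 0\le w_k\le L_k\},
\]
where $L_k\in[0,\infty]$ and the $\mathbf e_k\in\Z^m$ are linearly independent of norm at most $K$.

\begin{lemma}\label{boxes}
For the cell $\cC$ of a normal map there are sets $P\subset P'\subset\R^m$ such that $P$ is a union of $O_F(1)$ boxes, $P'$ contains the $1/K$-neighborhood of $P$, and
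\[
\log\R_+\cC\subset P,\qquad\exp(P'+i\R^m)\subset\cC^\delta.
\]
\end{lemma}

\begin{proof}
By \eqref{mono}, the logarithms of the inner and outer radii of the $k$-th fiber are within $1/10$ of affine functions $a_k,b_k$ of $\log|z_1|,\dots,\log|z_{k-1}|$, with integer slopes of size at most $K$. If a radius is absent, put $a_k=-\infty$ or $b_k=\infty$. Let
\[
P=\{a_k-1\le u_k\le b_k+1\text{ for all }k\},\qquad
P'=\{a_k-2\le u_k\le b_k+2\text{ for all }k\}.
\]
The two inclusions follow by induction on $k$, and the bound on the slopes gives the claim about neighborhoods. The inner radius is less than the outer one over the extended base. Hence $a_k-1<b_k+1$ wherever the first $k-1$ conditions defining $P$ hold.

We decompose $P$ by induction on $m$. It suffices to work over one box in the base, with coordinates $w_1,\dots,w_{m-1}$. If one of $a_m,b_m$ is infinite, take for $w_m$ the distance from $u_m$ to the finite endpoint. Otherwise $y=u_m-a_m+1$ ranges over $[0,h]$, where $h=h_0+\sum h_kw_k\ge0$ and $h_k\in\Z$ for $k\ge1$. If $h_k<0$, then $L_k$ is finite and we replace $w_k$ by $L_k-w_k$. So we may assume all $h_k\ge0$. The region is then the union of the box $\{0\le y\le h_0\}$ and, for each $k\ge1$ with $h_k>0$, the set
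\[
y=h_0+\sum_{1\le l<k}h_lw_l+h_ks,\qquad w_k=s+s',\qquad s,s'\ge0,\quad s+s'\le L_k.
\]
If $L_k=\infty$, this is a box, with $s,s'$ in place of $w_k,y$. Otherwise put $s''=L_k-s-s'$. The set is the union of three boxes, on each of which two of $s,s',s''$ range over $[0,L_k/2]$. In every case $u$ is an invertible affine function of the new coordinates, with integer slopes of size $\poly_F(D)$.
\end{proof}

\begin{lemma}\label{laurent}
Let $H$ be holomorphic on $\cC^\delta$, real on its positive real part, and bounded by $2$ on $\exp(P'+i\R^m)$. On each box of Lemma~\ref{boxes} we have $H(\exp u)=v(\xi_1,\eta_1,\dots,\xi_m,\eta_m)$, where $v$ is $K$-bounded, $\xi_k=e^{-w_k}$ and $\eta_k=e^{w_k-L_k}$. Here $\eta_k=0$ if $L_k=\infty$.
\end{lemma}

\begin{proof}
For some $\kappa=1/\poly_F(D)$, the function $H(\exp u)$ is holomorphic and bounded by $2$ on $-\kappa\le\operatorname{Re}w_k\le L_k+\kappa$. It is $2\pi i$-periodic in each $w_k$, so it has a Laurent expansion in the $\xi_k$. If $L_k=\infty$, boundedness excludes negative powers of $\xi_k$. Otherwise rewrite them as multiples of positive powers of $\eta_k$. Cauchy's formula on $|\xi_k|=e^\kappa$ or on $|\eta_k|=e^\kappa$, according to the sign of the exponent, bounds the resulting coefficients by $|c_\nu|\le2e^{-\kappa|\nu|}$. Thus $\sum|c_\nu|e^{\kappa|\nu|/2}\le2(1+4/\kappa)^m$.
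\end{proof}

\begin{proof}[Proof of Proposition~\ref{hyp}]
Keep the normal maps of $X$ with $\phi(\R_+\cC^\delta)\subset X$. Then $X$ is the union of the sets $\phi(\exp P)$, and $m\le\mu$ since $\phi$ is injective on $\R_+\cC$. If $\operatorname{Re}u\in P'$, then $\phi(\exp\operatorname{Re}u)\in X\subset[0,1]^n$. So \eqref{mono} gives $|\phi_k(\exp u)|\le e^{1/5}<2$. Apply Lemma~\ref{laurent} to each $\phi_k$ and each box, and put $\eps_k=e^{-L_k}$. On the product of the $\Gamma_{\eps_k}$, the map $v$ is the composition of $\phi$ with a monomial map of degree $\poly_F(D)$, and so is controlled.
\end{proof}

\section{The number of charts}

By Proposition~\ref{hyp}, it remains to parameterize one hyperbola, with bounds for all monomials at once.

\begin{lemma}\label{curve}
Let $r\ge2$ and $K\ge1$. The set $\Gamma_\eps$ is covered by $O(\log(Kr))$ maps $(\xi,\eta):I\to\Gamma_\eps$, rational of degree at most $r$, such that
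\[
[\xi^a\eta^b]_j\le(1+1/K)^{a+b}\qquad\text{for all integers }a,b\ge0,\ 0\le j\le r.
\]
\end{lemma}

\begin{proof}
Since $\xi\eta=\eps\le1$, we need only bound $g=\xi^\nu$ and $g=\eta^\nu$ for $\nu\ge1$. By symmetry it suffices to cover the part $\xi\ge\eta$. Put $s_0=\eps^{1/(2r)}$ and
\[
\xi=s^r,\qquad\eta=(s_0^2/s)^r,\qquad s_0\le s\le1,\quad s>0.
\]
We estimate $g$ at complex points $\zeta$ near $s$, and apply Cauchy's inequality.

If $s\le1/2$ and $|\zeta-s|\le s/3$, then $|\zeta|$ and $s_0^2/|\zeta|$ are at most $3s/2<1$. Hence for $j\le r$,
\[
[g]_j\le(3s/2)^r(3/s)^j\le5^j.
\]
If $s\ge1/2$ and $|\zeta-s|\le(1-s)/2$, then $s^2\le|\zeta|\le1$, so $|g(\zeta)|\le1$. If $s\ge1/2$ and $|\zeta-s|\le\tau=1/(8Kr)$, then $|\zeta|$ and $s_0^2/|\zeta|$ are at most $e^{4\tau}$, so $|g(\zeta)|\le e^{\nu/(2K)}\le(1+1/K)^\nu$.

Altogether $[g]_j\le(1+1/K)^\nu\rho(s)^{-j}$, where $\rho(s)=1/5$ for $s\le1/2$ and $\rho(s)=\max\{(1-s)/2,\tau\}$ otherwise. Cut $[s_0,1]$ at those of the points $1/6$, $1/3$ and $1-\frac12(2/3)^l$, $l=0,1,\dots$, which it contains, stopping once $\frac12(2/3)^l\le\tau$. This gives $O(\log(Kr))$ open intervals, each no longer than the infimum of $\rho$ on it. Parameterize them affinely, and cover their nonzero endpoints by constant maps.
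\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Compose each map $v$ of Proposition~\ref{hyp} with all products of maps from Lemma~\ref{curve}. This covers $X$ by $\poly_F(D)(\log(Kr))^\mu$ maps $\phi:I^m\to X$ of format $O_F(1)$ and degree $\poly_F(D,r)$. Each monomial of $v$ becomes a product of functions of separate variables. So for $|\alpha|\le r$ the differentiated series converges uniformly, and
\[
[\phi]_\alpha\le\max\sum_\nu|c_\nu|(1+1/K)^{|\nu|}\le K,
\]
the maximum being over the components of $v$. Cover $I^m$ by $O(K)^m$ open subcubes of side $1/K$ and rescale. This gives $[\phi]_\alpha\le1$ for $1\le|\alpha|\le r$, and the case $\alpha=0$ holds since $X\subset[0,1]^n$. Add dummy variables if $m<\mu$. Finally, $\log(Kr)\le\poly_F(D)\log r$.
\end{proof}

The lower bound is a finite-order version of the hyperbolic obstruction to uniform analytic parameterizations of the hyperbolas, discussed in~\cite{BN}.

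\begin{proof}[Proof of Theorem~\ref{B}]
Put $\eps=2^{2-r}$. Let $(\xi,\eta)$ be one of the $\mu$ pairs of components of a chart. Fix a point and a coordinate direction $l$, and let $P(\tau),Q(\tau)$ be the Taylor polynomials of order $r$ of $\xi,\eta$ in that direction. On $|\tau|\le1/2$ we have $|P|,|Q|<2$. As $PQ-\eps$ vanishes to order $r+1$ at $0$, the Schwarz lemma gives
\[
|PQ-\eps|\le5\cdot2^{-r-1}<\eps\qquad\text{for }|\tau|\le1/4.
\]
Thus $h=\log(2/|P|)$ is positive and harmonic on this disc, and Harnack's inequality gives $|\nabla h(0)|\le8h(0)$. Hence $|\partial_l\log\log(2/\xi)|\le8$ on $I^\mu$.

In the coordinates $\log\log(2/\xi_k)$, $1\le k\le\mu$, the image of a chart therefore lies in a cube of side $8\mu$. In the same coordinates $X$ is a cube of side $\log(r-1)$. Compare volumes.
\end{proof}

\section{Estimates in one variable}

From now on we work either in $\cS(\exp)$ or in $\Ranexp$. In the second case, \emph{controlled} means definable, \emph{few} means finitely many, and $K,A$ and $O_F(1)$ stand for constants depending on the given families. They never depend on the parameter $\lambda$.

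A \emph{cut set} is a controlled set $\Sigma\subset\Lambda\times\R$ whose fibers $\Sigma_\lambda$ are finite and contain $0$. We write $d=\dist(x,\Sigma_\lambda)$ and $\omega(j)=\log(e+j)$. In this section all derivatives are taken in $x$.

\begin{proposition}\label{cauchy}
For every controlled function $f(\lambda,x)$ on $\Lambda\times\R$ there is a cut set off which $f$ is smooth in $x$ and satisfies
\begin{equation}\label{star}
[f]_j\le(1+|f|)\Big(\frac{K\log^A(e+j+|f|)}{d}\Big)^j\qquad\text{for all }j\ge1.
\end{equation}
\end{proposition}

We say that a property holds \emph{piecewise} if it holds on each of few controlled sets covering the domain. Partial functions are extended by zero. The fiberwise boundaries of the pieces can be added to the cut set, so it suffices to prove \eqref{star} piecewise. The proof is by induction on the nesting of exponentials, using the following lemma.

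\begin{lemma}\label{step}
Suppose that, piecewise, $f=0$ or
\begin{equation}\label{nf}
f=\pm e^GV,\qquad V=v(e^{G_1},\dots,e^{G_s}),\qquad G_i\le0,\qquad1/K\le V\le K,
\end{equation}
where $s=O_F(1)$, the series $v$ is $K$-bounded, and $G,G_1,\dots,G_s$ satisfy the conclusion of Proposition~\ref{cauchy}. Then so does $f$.
\end{lemma}

\begin{proof}
Take a common cut set, and fix $\lambda,x,j$. We first treat $e^G$. Let $T$ be the Taylor polynomial of $G$ of order $j$ at $x$, and put $R=d/(K\log^A(e+j+|G|))$. For $0<\theta\le1/3$ we have
\[
|T(\tau)-G|\le\tfrac32\theta(1+|G|)\qquad\text{on }|\tau|\le\theta R.
\]
We apply Cauchy's inequality to $e^T$. If $G\ge0$, take $\theta=1/(3(1+G))$ to get $[e^G]_j\le e^{G+1/2}(3(1+G)/R)^j$. This suffices, since $1+G\le2\log(e+j+e^G)$. If $G<0$, take $\theta=1/3$ to get $[e^G]_j\le e^{(1-|G|)/2}(3/R)^j$. With $y=|G|/j$ we have $\log(e+j+|G|)\le\omega(j)(1+y)$, so
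\[
e^{-|G|/2}\log^{Aj}(e+j+|G|)\le\big(e^{-y/2}(1+y)^A\omega(j)^A\big)^j\le\big(O_A(1)\,\omega(j)^A\big)^j.
\]
Thus $e^G$ satisfies \eqref{star}, and so does each $e^{G_i}$.

Let $v$ be $K_0$-bounded. Since $e^{G_i}\le1$, its Taylor polynomial of order $j$ is bounded by $1+1/K_0$ on a disc of radius $d/(K\omega(j)^A)$. Substituting these polynomials in $v$ gives $[V]_l\le K_0(K\omega(j)^A/d)^l$ for $l\le j$. Now use the Leibniz rule and the bound $e^G\le K|f|$.
\end{proof}

\subsection{The sharp case}
A \emph{term} is a composition of functions in $\cS$, of $\exp$, and of $\log$, the last being extended by zero. Its \emph{depth} is the maximal number of nested exponentials. A term is \emph{controlled} if it has $O_F(1)$ symbols and its functions from $\cS$ are controlled.

\begin{theorem}[{\cite[Sections 1.2 and 2]{BCN2}}]\label{bcn}
The structure $\cS(\exp)$ has a sharply o-minimal filtration with sharp cell decomposition, in which controlled terms define controlled functions. Every controlled function is piecewise given by controlled terms.
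\end{theorem}

This is the filtration meant in Theorem~\ref{Cthm}. We note that the complex exponential on the unit disc is definable in $\cS$. Indeed, some nonconstant normal map of the graph of $\exp|_{[0,1]}$ satisfies $\phi_2=\exp\phi_1$ on the positive real part, hence on the whole cell, and one concludes by the functional equation. So the complex logarithm near $1$ is definable as well.

We will twice use the following observation. Let $f=\Phi(g_1,\dots,g_p)$ with $\Phi$ controlled in $\cS$, and take the normal maps of the graph of $\Phi$. Piecewise we have
\begin{equation}\label{factor}
(g_1,\dots,g_p,f)=\phi(z),\qquad z\in\R_+\cC,
\end{equation}
for a single $\phi$. The last fiber of $\cC$ is a point, since the image lies in a graph. Each $z_i$ is a controlled $\cS$-definable function of $g_1,\dots,g_i$.

\begin{lemma}\label{depth0}
Proposition~\ref{cauchy} holds for controlled terms of depth $0$.
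\end{lemma}

\begin{proof}
Call $f$ \emph{extendable} if, for some cut set, $f(\lambda,\cdot)$ continues holomorphically to every disc $|\zeta-x|<d/K$, and the continuation $\tilde f$ is a controlled function of $(\lambda,x,\zeta)$. We claim that, given $K_0=\poly_F(D)$, we can then enlarge $\Sigma$ and $K$ so that on each disc
\begin{equation}\label{rel}
\tilde f\equiv0\qquad\text{or}\qquad|\log(\tilde f(\zeta)/f(x))|\le1/K_0.
\end{equation}
The continuations over one component of $\R\smallsetminus\Sigma_\lambda$ glue to a definable holomorphic function on the union of the discs. If it is not identically zero, it has finitely many zeros, and we add their real parts to $\Sigma_\lambda$. Now $\tilde f$ vanishes identically or nowhere on each disc. In the second case, the set where $\tilde f$ is real meets each radius in few components. Thus $|\operatorname{Im}\log(\tilde f/f(x))|\le K$, and the Borel--Carath\'eodory inequality gives \eqref{rel} on a disc smaller by a factor $\poly_F(D)$.

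By \eqref{rel} and Cauchy's inequality, extendable functions satisfy \eqref{star}. By \eqref{rel} again, logarithms of extendable functions are extendable, as are $q$-th roots of nonnegative ones for $0<|q|\le K$.

The variables are extendable, so it remains to treat $f=\Phi(g_1,\dots,g_p)$ with all $g_i$ extendable. Work on a piece where \eqref{factor} holds, and suppose that $z_1,\dots,z_{i-1}$ are extendable. By \eqref{rel} and Lemma~\ref{boxes}, we can arrange that their continuations take values in the projection of $\cC^\delta$. Hence $\theta_i(z_1,\dots,z_{i-1})$ is extendable. For $i\le p$, the function $z_i$ is zero or equals $(\pm(g_i-\theta_i))^{1/q_i}$, so it is extendable too. For $i=p+1$ we have $f=\theta_{p+1}$.
\end{proof}

The next lemma uses the elimination argument of Lion--Rolin~\cite{LR} and van den Dries--Speissegger~\cite{DS}, made effective in~\cite{BCN2}. We include a proof because we need a particular form of the unit.

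\begin{lemma}\label{prep}
A controlled term of depth $\ell\ge1$ is piecewise zero or of the form \eqref{nf}, where $G$ and the $G_i$ are controlled terms of depth less than $\ell$.
\end{lemma}

\begin{proof}
Call a controlled term \emph{low} if its depth is less than $\ell$. Call $f$ \emph{simple} if
\[
f=\Phi(g_1,\dots,g_p,e^{a_{p+1}},\dots,e^{a_{p+k}}),
\]
with $\Phi$ controlled in $\cS$ and all $g_i,a_i$ low. We show by induction on $k$ that a simple $f$ has the required form, and that $\log f$ is piecewise simple. Factor $f$ as in \eqref{factor}. The functions $\log z_i$ for $i\le p$ are low. If $p<i\le p+k$ and $\theta_i=0$ on $\R_+\cC$, then $\log z_i=a_i/q_i$ is low as well.

Suppose that $\theta_i$ is not identically zero on $\R_+\cC$ for some $p<i\le p+k$, and take the least such $i$. Write $\phi_i=cz^\alpha U$ as in \eqref{mono}, in the variables $z_1,\dots,z_i$. We claim that $\alpha_i=0$. This is clear for a point fiber. Otherwise, Theorem~\ref{carmon}(iii) gives $|z_i^{q_i}|\le|\theta_i|/2$ at a positive real point. So the winding number $\alpha_i$ of $\phi_i$ along the circle through $z_i$ is zero. It follows that
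\[
h=a_i-\log c-\langle\alpha,\log z\rangle
\]
is low, $|h|\le1/10$, and $e^{a_i}=cz^\alpha e^h$. The last expression is an $\cS$-definable function of $h$ and the first $i-1$ arguments of $\Phi$. Thus $f$ is simple with $k-1$ exponentials on this piece, and induction applies.

If there is no such $i$, all coordinates of $\log z$ are low. Either $f=0$, or $f=cz^\alpha U(z)$ as in \eqref{mono}. In the second case put $G=\log|c|+\langle\alpha,\log z\rangle$. Then $\log|f|=G+\log U(z)$ is simple, since $\log|_{[1/2,2]}$ is in $\cS$. Split the piece according to the box containing $\log z$, and apply Lemma~\ref{laurent} to $U$. The box coordinates are affine in $\log z$, hence low. This gives \eqref{nf}, with the $G_i$ among the functions $-w_l$ and $w_l-L_l$.

So the piecewise simple functions are closed under $\log$ and under functions in $\cS$. They include the variables and the exponentials of low terms, and therefore all controlled terms of depth $\ell$.
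\end{proof}

Proposition~\ref{cauchy} for $\cS(\exp)$ follows from Theorem~\ref{bcn} and Lemmas~\ref{step}, \ref{depth0} and~\ref{prep}, by induction on depth.

\subsection{The case of \texorpdfstring{$\Ranexp$}{R an,exp}}
Here we use Opris's form of the Lion--Rolin theorem \cite[Theorem C]{O}. Every definable $f(\lambda,x)$ is piecewise a composition of globally subanalytic functions, $\log$ and $\exp$. Let $\ell$ bound its exponential number, that is, the nesting of $\exp$. The theorem gives a finite cell decomposition of $\{x\ne0\}$ such that on each cell
\[
f=M_0\cdot v(M_1,\dots,M_s),\qquad M_i=b_i(\lambda)\,e^{c_i(\lambda,x)}\prod_l|y_l|^{q_{il}}.
\]
Here $y_0=x-\Theta_0(\lambda)$ and $y_l=\log|y_{l-1}|-\Theta_l(\lambda)$ do not vanish, the $b_i,\Theta_l$ are definable, and the $q_{il}$ are rational. We have $|M_i|\le1$ for $i\ge1$, the series $v$ converges near $[-1,1]^s$, and $v(M_1,\dots,M_s)$ lies between two positive constants. The $c_i$ have exponential number less than $\ell$, and vanish if $\ell=0$.

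After splitting by the signs of the $b_i$, this has the form \eqref{nf}. By Lemma~\ref{step}, it suffices to prove \eqref{star} for each $\log|M_i|$ with $M_i\ne0$. If $\ell\ge1$, regard the values of $b_i,\Theta_l$ as additional parameters. Then $\log|M_i|$ has exponential number less than $\ell$, and induction applies.

Let $\ell=0$, and let the open interval $J$ be a fiber of the cell. By induction on $l$, the function $|y_l|=\pm y_l$ continues holomorphically to $J\cup(\CC\smallsetminus\R)$ and maps each open half-plane into one of the two half-planes. So its logarithm has imaginary part bounded by $\pi$. Carath\'eodory's coefficient inequality gives $[\log|y_l|]_j\le2\pi d^{-j}$. This completes the proof of Proposition~\ref{cauchy}.

\section{Smooth parameterizations with the exponential}

A \emph{weight} is a sequence $W_k=K\omega(k)^A$. Like $K$ and $A$, it may increase from line to line. Note that $W_{ck}^{\,c}$ is bounded by a weight when $c=O_F(1)$. A smooth map $g$ is \emph{log-mild} if $[g]_\alpha\le W_{|\alpha|}^{|\alpha|}$ for all $\alpha\ne0$. For a family, the weight must be the same for all members. Theorems~\ref{Cthm} and~\ref{D} will follow by applying the next proposition once for each variable.

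\begin{proposition}\label{onemore}
Let $f:\Lambda\times I\times I^m\to[-1,1]^n$ be controlled, and let the family $f(\lambda,x,\cdot)$ be log-mild. There are few controlled maps $\psi_i:\Lambda_i\times I\to I$, with $\Lambda_i\subset\Lambda$, such that the families $(t,y)\mapsto f(\lambda,\psi_i(\lambda,t),y)$ are log-mild. For each $\lambda$, the sets $\psi_i(\lambda,I)$ with $\lambda\in\Lambda_i$ cover $I$.
\end{proposition}

\subsection{Interpolation}
Cubes are open and parallel to the axes, and $C$ denotes a constant depending only on the number of variables. If a polynomial $P$ has degree less than $n$ in each variable, and $|P|\le M$ on a cube of side $s$, then on that cube
\begin{equation}\label{bw}
[P]_\alpha\le C^nMs^{-|\alpha|}.
\end{equation}
Indeed, the Bernstein--Walsh inequality bounds $P$ by $C^nM$ on the polydisc of radius $s$ about any point of the cube.

\begin{lemma}\label{small}
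If $g$ is log-mild on $I^N$ and $|g|\le\eps\le1$, then $[g]_\alpha\le\eps^{1/2}W_{|\alpha|}^{|\alpha|}$ for all $\alpha\ne0$, with a weight independent of $\eps$.
\end{lemma}

\begin{proof}
Let $k=|\alpha|$ and $s=\eps^{1/(2k)}$. Choose a cube of side $s$ in $I^N$ containing the given point. On it, the Taylor polynomial of order $2k-1$ at that point is bounded by $\eps+(NW_{2k}s)^{2k}\le2\eps(NW_{2k})^{2k}$. Apply \eqref{bw}.
\end{proof}

The next lemma is proved by the method of Journ\'e's regularity lemma~\cite{J}.

\begin{lemma}\label{transfer}
Let $m\ge1$, $p=2m$ and $g:I\times I^m\to[-1,1]$. Suppose that the family $g(x,\cdot)$ is log-mild. Suppose also that for every $x_0\in I$, every cube $Q\subset I^m$ of side $h$ contains a cube $Q'$ of side $h/K$ such that, for $y\in Q'$, the function $g(\cdot,y)$ is smooth on $I\cap(x_0-h^p,x_0+h^p)$ and satisfies $[g(\cdot,y)]_j\le(W_jh^{-p})^j$ there for all $j\ge1$. Then $g$ is log-mild.
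\end{lemma}

\begin{proof}
Fix $k\ge2$ and put $n=2pk$. We first show that for each cube $B=J\times Q_0\subset I^{m+1}$ of side $s$ there is a polynomial $P_B$, of degree less than $n$ in each variable, with
\begin{equation}\label{approx}
|g-P_B|\le(V_ks)^k\quad\text{on }B,
\end{equation}
where $V$ is a weight.

Put $h=s^{1/(2p)}$. Choose $x_0\in J$ and a cube $Q$ of side $h$ with $Q_0\subset Q\subset I^m$. In the corresponding $Q'$, take a product grid $\{y_\nu\}$ of $n^m$ points with spacing $h/(Kn)$. Its Lagrange polynomials $L_\nu$ satisfy, on $Q$,
\[
\sum_\nu|L_\nu|\le\Big(\frac{(2Kn)^{n-1}}{(n-1)!}\Big)^m\le(2eK)^{mn}=:M.
\]
On $Q$, each $g(x,\cdot)$ is within $(mW_nh)^n$ of a Taylor polynomial of order $n-1$, which interpolation reproduces. On $J$, each $g(\cdot,y_\nu)$ is within $(W_nh^{-p}s)^n\le(W_nh)^n$ of its Taylor polynomial $T_\nu$ of order $n-1$ at $x_0$. So $P_B=\sum T_\nu(x)L_\nu(y)$ satisfies $|g-P_B|\le(1+2M)(mW_nh)^n$. Since $h^n=s^k$, this proves \eqref{approx}.

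Let $|\alpha|=k-1$. Choose cubes $B=B_l\subset\dots\subset B_0=I^{m+1}$ of sides $s_i$, with $s_i=2^{-i}$ for $i<l$ and $s_{l-1}\le2s_l$. On $B_i$ we have $|P_{B_i}-P_{B_{i-1}}|\le2(2V_ks_i)^k$. Summing the bounds \eqref{bw} gives, on $B$,
\[
[P_B]_\alpha\le C^k(1+V_k^k)+\sum_{i\ge1}(CV_k)^ks_i\le(CV_k)^k.
\]
The nodes of a finite difference $\Delta_t^\alpha$ with small step $t$ lie in a cube of side $kt$. Using \eqref{approx} on that cube, we get
\[
|\Delta_t^\alpha g|\le\alpha!\,(CV_k)^kt^{k-1}+2^k(V_kkt)^k.
\]
For $k=2$ this shows that $g$ is continuous. Dividing by $t^{k-1}$ and letting $t\to0$, we see that the distributional derivative $\partial^\alpha g$ is bounded by $\alpha!\,(CV_k)^k$. This holds for all $\alpha\ne0$, so $g$ is smooth. As $k\le2|\alpha|$, it is log-mild.
\end{proof}

\subsection{A common cut set}
Proposition~\ref{cauchy} gives a cut set for $f(\lambda,\cdot,y)$ which depends on $y$. We now remove this dependence.

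\begin{lemma}\label{common}
Let $f:\Lambda\times\R\times I^m\to[-1,1]^n$ be controlled, and let the family $f(\lambda,x,\cdot)$ be log-mild. There is a cut set $\Sigma\subset\Lambda\times\R$ such that $f(\lambda,\cdot,\cdot)$ is smooth on $(\R\smallsetminus\Sigma_\lambda)\times I^m$ and
\[
[f]_{(j,\beta)}\le W_k^k\,d^{-j},\qquad k=j+|\beta|.
\]
\end{lemma}

\begin{proof}
We may assume $n=1$. Proposition~\ref{cauchy}, with parameters $(\lambda,y)$, gives a cut set with fibers of size at most some $N\le K$. Suppress $\lambda$, and let $d_0(x,y)$ be the distance from $x$ to its fiber. Then $[f(\cdot,y)]_j\le(W_j/d_0)^j$. This settles the case $m=0$, so let $m\ge1$.

Call $(x,\rho)$ \emph{good} if every cube $Q\subset I^m$ of side $h$ contains a cube of side $h/K_1$ on which $d_0(x,\cdot)\ge2\rho h^{2m}$. The constant $K_1$ is chosen below. Let $\rho(x)$ be the supremum of the $\rho\ge0$ for which $(x,\rho)$ is good. It is finite since $d_0\le|x|$, and it is a controlled function of $(\lambda,x)$.

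We claim that every bounded open interval $J$ contains a point with $\rho(x)\ge|J|/(72N^2)$. For every $y$ we have $\int_Jd_0^{-1/2}dx\le3N|J|^{1/2}$. So some $x\in J$ satisfies
\[
\int_{I^m}d_0(x,y)^{-1/2}\,dy\le3N|J|^{-1/2}.
\]
Put $\rho=|J|/(72N^2)$. By Markov's inequality, for any cube $Q$ of side $h$ the set $E_0=\{y\in Q:d_0(x,y)\ge2\rho h^{2m}\}$ has measure at least $h^m/2$. For $1\le i\le m$, let $E_i$ consist of those $y$ for which the segment of length $h/K_1$ from $y$ in the $i$-th coordinate direction lies in $E_{i-1}$. These sets are controlled independently of $K_1$. Thus they meet each coordinate line in at most $N'\le K$ components, with $N'$ independent of $K_1$. Passing from $E_{i-1}$ to $E_i$ removes measure at most $N'h^m/K_1$. For $K_1=4mN'$ the set $E_m$ is nonempty, so $E_0$ contains a cube of side $h/K_1$. This proves the claim.

Choose a cut set $\Sigma$ such that $\rho(\cdot)$ is monotone on each complementary interval. For instance, take $0$ and the points near which it is not continuous and either constant or strictly monotone. Applying the claim to $(x-d,x)$ and $(x,x+d)$ gives $\rho(x)\ge d(x)/(72N^2)$.

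Fix $x_1\notin\Sigma_\lambda$. Put $\rho_1=d(x_1)/(300N^2)$, and let $J_1$ be the interval of length $\rho_1$ centered at $x_1$. Then $(x_0,\rho_1)$ is good for every $x_0\in J_1$. For $y$ in one of the resulting subcubes and $|x-x_0|<\rho_1h^{2m}$, we have $d_0(x,y)\ge\rho_1h^{2m}$. After rescaling $J_1$ to $I$, Lemma~\ref{transfer} applies and gives the required bound at $x_1$.
\end{proof}

\subsection{Proof of the parameterization theorems}
We use the following rule for substitutions. Let $j\ge1$, and suppose that $[g]_{(l,\beta)}\le MR^{-l}$ at $(x,y)$ for $1\le l\le j$. Let $\psi$ be real analytic with $\psi(t)=x$, and holomorphic with $|\psi-x|\le R/2$ on the disc of radius $a$ about $t$. Then, at $(t,y)$,
\begin{equation}\label{sub}
[g(\psi(\cdot),\cdot)]_{(j,\beta)}\le Ma^{-j}.
\end{equation}
To see this, substitute $\psi$ in the nonconstant part of the Taylor polynomial of order $j$ of $\partial_y^\beta g(\cdot,y)/\beta!$, and apply Cauchy's inequality.

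\begin{proof}[Proof of Proposition~\ref{onemore}]
Given a cut set, cell decomposition lets us pass to few subsets of $\Lambda$ over which the cut points are controlled functions of $\lambda$. We cover these points by constant maps and treat each complementary interval separately. We do this without further mention, and suppress $\lambda$. Functions are extended by zero when we apply Lemma~\ref{common}. Since only $x$ is reparameterized, the derivatives in $y$ alone keep their bounds throughout. We write $k=j+|\beta|$.

\emph{Step 1: a Lipschitz bound.} This step is classical, see~\cite{PW}. By Lemma~\ref{common}, we may work on an interval where $f$ is smooth and $M(x)=\sup_y\|\partial_xf(x,y)\|$ is finite. Choose a controlled $\gamma(x)\in I^m$ with $\|\partial_xf(x,\gamma(x))\|\ge M(x)/2$. Cut further, so that the curve
\[
c(x)=(x,\gamma(x),f(x,\gamma(x)))
\]
is $C^1$ and one fixed coordinate has the derivative of largest modulus. That coordinate is a diffeomorphism onto an interval of length at most $2$. Let $\chi$ be its inverse, rescaled to have domain $I$. Then $\|(c\circ\chi)'\|\le2$, and the chain rule gives $M(\chi)|\chi'|\le4(1+mW_1)$. Replacing $f$ by $f(\chi(\cdot),\cdot)$, we may assume that $f$ is $K$-Lipschitz in $x\in I$.

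\emph{Step 2: a logarithmic coordinate.} Apply Lemma~\ref{common} to the new $f$, and add $1$ to the cut set. Each half of a complementary interval in $I$ is given by $x=x_0\pm be^{-u}$, $u>0$, where $b\le1$ and $d=be^{-u}$. Put
\[
H(u,y)=f(x_0\pm be^{-u},y).
\]
By \eqref{sub} with $R=d$ and $a=1/3$, the map $H$ is log-mild on $(0,\infty)\times I^m$. By Step 1, $\|H(u',y)-H(u,y)\|\le Ke^{-u}$ for $u'\ge u$.

\emph{Step 3: a second cut set.} The map $H$ is controlled, so Lemma~\ref{common} applies to it and gives a cut set $\Sigma'$. Put $R(u)=1+\dist(u,\Sigma'_\lambda)$. Using that lemma where $R\ge2$, and Step 2 elsewhere, we get $[H]_{(j,\beta)}\le W_k^kR(u)^{-j}$ for all $u>0$.

Fix $u$. On $[u,u+R(u)/2]$ we have $R\ge R(u)/2$. So the map
\[
(\tau,y)\longmapsto\big(H(u+\tau R(u)/2,y)-H(u,y)\big)/K
\]
is log-mild on $I^{m+1}$, uniformly in $u$, and bounded by $e^{-u}$. Applying Lemma~\ref{small} and letting $\tau\to0$ gives
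\begin{equation}\label{decay}
[H]_{(j,\beta)}(u,y)\le e^{-u/2}\,W_k^k\,R(u)^{-j}\qquad\text{for }j\ge1.
\end{equation}

\emph{Step 4: the final substitution.} Apart from few points, $(0,\infty)$ is covered by few intervals of the form $u=u_0\pm v$, $0<v<L\le\infty$, on which $\dist(u,\Sigma'_\lambda)=v$. There $R(u)=1+v$, and $u\ge v$ because $0\in\Sigma'_\lambda$. Substitute
\[
1+v=\exp(1/t-1),
\]
so that $t$ ranges over a subinterval of $I$. If $|\tau-t|\le t^2/4$, then $|1/\tau-1/t|\le1/3$, and hence $|v(\tau)-v(t)|\le(1+v(t))/2$. By \eqref{sub} and \eqref{decay}, for $j\ge1$,
\[
[H(u(\cdot),\cdot)]_{(j,\beta)}\le e^{-v/2}\,W_k^k\,(4/t^2)^k.
\]
Now $1/t=1+\log(1+v)\le(1+\log k)(1+v/k)$, and $e^{-v/2}(1+v/k)^{2k}\le4^k$. So the right-hand side is at most $(16(1+\log k)^2W_k)^k$, and the composition is log-mild. Rescaling the range of $t$ to $I$ does not increase derivatives. All substitutions used are controlled, and the proposition follows.
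\end{proof}

\begin{proof}[Proof of Theorems~\ref{Cthm} and~\ref{D}]
By cell decomposition, the given set or family is the fiberwise union of the images of few controlled maps $f:\Lambda\times I^\mu\to[0,1]^n$. It therefore suffices to prove the following by induction on $m$. For each controlled $f:\Lambda\times I^m\to[0,1]^n$ there are few controlled maps $\phi_i:\Lambda_i\times I^m\to I^m$, with $\Lambda_i\subset\Lambda$, whose images cover $I^m$ for every $\lambda$, and for which the families $f(\lambda,\phi_i(\lambda,\cdot))$ are log-mild.

The case $m=0$ is trivial. Given $f(\lambda,x,y)$ on $\Lambda\times I\times I^m$, apply the case $m$ with parameters $(\lambda,x)$. Decompose each resulting parameter set in $\Lambda\times I$ into few controlled cells. The fibers of a cell over its base in $\Lambda$ are points or intervals, and we parameterize them affinely by $I$. Then $f(\lambda,x,\phi_i(\lambda,x,y))$ satisfies the hypothesis of Proposition~\ref{onemore}. That proposition reparameterizes $x$ so that the composition is log-mild in all $m+1$ variables, which completes the induction.
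\end{proof}

\end{document}
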